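\documentclass{llncs}
\usepackage{amsmath,amssymb}
\usepackage{boxedminipage}
\usepackage{hyperref}
\hypersetup{hypertexnames=false}

\newcommand{\problemdef}[3]{
\begin{center}
\begin{boxedminipage}{.99\textwidth}
\textsc{#1}\\[2pt]
\begin{tabular}{r p{0.8\textwidth}}
\textit{~~~~Instance:} & #2\\
\textit{Question:} & #3
\end{tabular}
\end{boxedminipage}
\end{center}}

\newcommand{\NP}{{\sf NP}}
\newcommand{\FPT}{{\sf FPT}}
\newcommand{\Wone}{{\sf W[1]}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cT}{{\cal T}}
\newcommand{\eps}{\varepsilon}
\newcounter{ctrclaim}[theorem]
\newcommand{\clm}[1]{\medskip\refstepcounter{ctrclaim}\noindent{\bf Claim \thectrclaim. }{\em #1}\par\smallskip\noindent}

\title{Independent Feedback Vertex Set for Graphs Without Long Induced Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
The {\sc Independent Feedback Vertex Set} problem asks for a small independent set that meets every cycle of a graph.
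Bonamy, Dabrowski, Feghali, Johnson and Paulusma solved it in polynomial time for $P_5$-free graphs and showed that it is \NP-complete for $H$-free graphs whenever~$H$ is not a linear forest.
We give a polynomial-time algorithm for $P_r$-free graphs for every fixed~$r$, which completes the classification for $H$-free graphs.
The degree of the polynomial must depend on~$r$ unless $\FPT=\Wone$.
The same method solves {\sc Independent Odd Cycle Transversal} and {\sc List $3$-Colouring} in polynomial time for $P_r$-free graphs for every fixed~$r$; even for {\sc $3$-Colouring} the cases $r\geq 8$ were open.
It also solves {\sc Dominating Induced Matching} for these graphs and, if the clique number is bounded, {\sc Feedback Vertex Set} and {\sc Vertex Cover}.
\end{abstract}

\section{Introduction}\label{s-intro}

One way to measure how far a graph is from having some property is to count the vertices that must be deleted to achieve it.
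For the properties of being acyclic, bipartite and edgeless this gives the problems {\sc Feedback Vertex Set}, {\sc Odd Cycle Transversal} and {\sc Vertex Cover}.
If we forbid the deletion of two adjacent vertices, then these become partition problems, closely tied to graph colouring.

An {\em independent feedback vertex set} of a graph~$G$ is an independent set~$S$ for which $G-S$ is a forest.
Our main subject is the following problem.

\problemdef{Independent Feedback Vertex Set}{a graph~$G$ and an integer~$k$.}{is there an independent feedback vertex set of~$G$ with at most~$k$ vertices?}

\noindent
The {\sc Near-Bipartiteness} problem asks only whether such a set exists.
If $G-S$ is merely required to be bipartite, then we obtain {\sc Independent Odd Cycle Transversal}, for which the existence question is {\sc $3$-Colouring}.

We study these problems on {\em $H$-free} graphs, which are the graphs that do not contain~$H$ as an induced subgraph.
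We write~$P_r$ for the $r$-vertex path, and a {\em linear forest} is a graph whose components are paths.

\subsection{Related Work}

Tamura, Ito and Zhou~\cite{TIZ15} solved {\sc Independent Feedback Vertex Set} in polynomial time for $P_4$-free graphs.
Bonamy et~al.~\cite{BDFJP19} gave an $O(n^{16})$-time algorithm for $P_5$-free graphs, and proved \NP-completeness for $H$-free graphs when~$H$ contains a cycle or a claw.
They obtained the same results for {\sc Independent Odd Cycle Transversal}, and left both problems open for $P_r$-free graphs with $r\geq 6$.
We know of no later polynomial-time algorithm for any of these cases.

For {\sc $3$-Colouring}, and also for its list version, polynomial time was known for $r\leq 7$~\cite{BCMSSZ18} and quasi-polynomial time for every~$r$~\cite{PPR21}.
Rz\k{a}\.zewski~\cite{Rz26} records the belief that polynomial time is possible for every~$r$, and proves that the problem is \Wone-hard with parameter~$r$.
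{\sc Dominating Induced Matching} asks for a partition of the vertices into an independent set and a set inducing a $1$-regular graph.
It was solved for $r\leq 10$~\cite{BM24}, and a conjecture of Hertz et~al.~\cite{HLRZW18} predicts that it is polynomial-time solvable for every~$r$.

{\sc Vertex Cover} and {\sc Feedback Vertex Set} can be solved in polynomial time for $r\leq 6$~\cite{ACPRT21,CMPPR24,GKPP22} and in quasi-polynomial time for every~$r$~\cite{GL20,GLPPR21}.
For graphs of bounded clique number, Chudnovsky et~al.~\cite{CCKPR25} reached $r=7$.
Hajebi and Spirkl~\cite{HS26} proved that $P_r$-free graphs that also exclude an induced complete bipartite graph have bounded tree-independence number, which makes both problems tractable there; see also~\cite{CR26}.

\subsection{Our Contribution}

Our main result (Theorem~\ref{t-main}) is that {\sc Independent Feedback Vertex Set}, even with weights, is polynomial-time solvable for $P_r$-free graphs for every fixed~$r$.
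Together with the hardness results of~\cite{BDFJP19}, this settles its complexity for $H$-free graphs for every graph~$H$.
In Section~\ref{s-hard} we show that the dependence of the exponent on~$r$ cannot be avoided unless $\FPT=\Wone$.

The proof occupies Sections~\ref{s-structure} and~\ref{s-ind}.
Its starting point is that some large sets of vertices are cheap to guess.
For example, if~$x$ and~$y$ lie in the forest, then all but at most one of their common neighbours are deleted.
We call such sets {\em basic}.
Every dense part of the graph has a large intersection with a basic set.
In Section~\ref{s-structure} we show that, in a $P_r$-free graph, this alone implies that the graph can be taken apart using only a bounded number of basic sets at a time.
In Section~\ref{s-ind} we turn this into a dynamic program.

The argument depends on the problem only through the choice of basic sets.
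In Section~\ref{s-odd} we use monochromatic common neighbourhoods and obtain the same classification for {\sc Independent Odd Cycle Transversal} and {\sc $3$-Colouring}.
In Section~\ref{s-clique} we treat {\sc Feedback Vertex Set} and {\sc Vertex Cover} for graphs of bounded clique number.
Section~\ref{s-con} contains a summary and open problems.

Several ingredients come from earlier work.
The combination of linear programming duality, VC-dimension and random sampling follows Ding, Seymour and Winkler~\cite{DSW94}.
Hitting sets for families of bounded-size sets play a similar role in~\cite{CR26,HS26}.
Our refuges are a variant of the havens of Seymour and Thomas~\cite{ST93}, and we grow an induced path one vertex at a time in the spirit of Gy\'arf\'as~\cite{Gy87}.
The idea of repeatedly improving a table, with ties broken so that the optimum is unique, is due to Abrishami et~al.~\cite{ACPRT21}.

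\section{Hardness When~$r$ Is a Parameter}\label{s-hard}

We first show what kind of running time can be hoped for.
The reduction uses an encoding of cliques by intervals in the style of Fellows et~al.~\cite{FHRV09}.

\begin{theorem}\label{t-w1}
{\sc Independent Feedback Vertex Set} for $P_r$-free graphs is \Wone-hard when parameterized by~$r$.
\end{theorem}

\begin{proof}
We reduce from {\sc Multicoloured Clique}, which is \Wone-hard with parameter~$q$~\cite{FHRV09}.
An instance is a graph~$J$ whose vertex set is partitioned into independent sets $V_1,\ldots,V_q$, each numbered $1,\ldots,p$, and the question is whether~$J$ has a clique of size~$q$.
We say that a vertex of~$V_i$ has {\em class}~$i$ and that an edge between~$V_i$ and~$V_j$ has {\em class}~$\{i,j\}$.

Let~$Y$ consist of an element~$y_0$, an element~$y_\kappa$ for each class~$\kappa$, and two {\em tracks} $a^{ij}_1,\ldots,a^{ij}_p$ and $b^{ij}_1,\ldots,b^{ij}_p$ for each ordered pair $(i,j)$ with $i\neq j$.
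We represent each vertex and edge of~$J$ by a subset of~$Y$, which contains~$y_0$, the element of its class and the following further elements.
\begin{itemize}
\item For vertex~$k$ of~$V_i$, we take $a^{ij}_1,\ldots,a^{ij}_k$ and $b^{ij}_k,\ldots,b^{ij}_p$ for all $j\neq i$.
\item For an edge between vertex~$k$ of~$V_i$ and vertex~$l$ of~$V_j$, we take $a^{ij}_{k+1},\ldots,a^{ij}_p$ and $b^{ij}_1,\ldots,b^{ij}_{k-1}$, and likewise $a^{ji}_{l+1},\ldots,a^{ji}_p$ and $b^{ji}_1,\ldots,b^{ji}_{l-1}$.
\end{itemize}
Let~$X$ be the family of these sets.
Two of them {\em clash} if they share an element other than~$y_0$.
This happens exactly when they have the same class, or when they represent a vertex of some~$V_i$ and an edge with a different end-vertex in~$V_i$.
So~$J$ has a clique of size~$q$ if and only if~$X$ has $q+\binom q2$ members no two of which clash.

Construct~$G$ from the incidence graph of~$X$ and~$Y$ by adding, for each $y\in Y$, a new $4$-cycle whose vertices are all adjacent to~$y$.
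An independent feedback vertex set cannot contain~$y$, so it contains two opposite vertices of this $4$-cycle, and these two vertices meet every cycle that uses a vertex of the $4$-cycle.
For $X'\subseteq X$, the graph $G[X'\cup Y]$ is a forest if and only if no two members of~$X'$ clash.
Hence~$G$ has an independent feedback vertex set of size at most $2|Y|+|X|-q-\binom q2$ if and only if~$J$ has a clique of size~$q$.

Group the edges between~$X$ and~$Y$ by the class of the end in~$X$ and by the track of the end in~$Y$, treating~$y_0$ and each~$y_\kappa$ as a track of its own.
There are at most~$5q^2$ non-empty groups.
Within a group the neighbourhoods are nested, so an induced matching has at most one edge in each group.
Thus an induced path of $G[X\cup Y]$ has at most $15q^2+1$ vertices.
An induced path of~$G$ with at least four vertices can use vertices of the added $4$-cycles only as its ends.
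Therefore~$G$ is $P_{15q^2+4}$-free.\qed
\end{proof}

\section{The Structure of $P_r$-free Graphs}\label{s-structure}

Throughout this section $r\geq 2$ and~$c$ are fixed integers and $G=(V,E)$ is a $c$-colourable $P_r$-free graph.
None of our constants depends on~$G$.

We write~$N(v)$ and~$N[v]$ for the open and closed neighbourhoods of a vertex~$v$.
For $X\subseteq V$ we let $N[X]=\bigcup_{v\in X}N[v]$ and $N(X)=N[X]\setminus X$.
We call~$X$ {\em connected} if it is non-empty and~$G[X]$ is connected, and the {\em components} of~$X$ are the vertex sets of the components of~$G[X]$.
We identify a path with its vertex set where convenient.
As shortest paths are induced, any two vertices of a connected set are joined inside it by a path with fewer than~$r$ vertices.
A {\em distribution} is a probability distribution.

\begin{lemma}\label{l-ramsey}
There is a constant $\rho=\rho(r,c)\geq 2$ such that~$G$ does not contain distinct vertices $x_1,\ldots,x_\rho$ and vertices~$w_{ij}$ $(1\leq i<j\leq\rho)$ with $N(w_{ij})\cap\{x_1,\ldots,x_\rho\}=\{x_i,x_j\}$ for all $i<j$.
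\end{lemma}

\begin{proof}
Suppose that such vertices exist.
Fix a $c$-colouring of~$G$ and mark each pair $i<j$ with the colours of~$x_i$ and~$w_{ij}$.
If~$\rho$ is large enough, then Ramsey's theorem gives $r+1$ indices, say $1,\ldots,r+1$, all of whose pairs have the same mark.
Then $x_1,\ldots,x_r$ have one colour and $w_{12},w_{23},\ldots,w_{r-1,r}$ have another.
So $x_1w_{12}x_2w_{23}\cdots x_r$ is an induced path with more than~$r$ vertices, a contradiction.\qed
\end{proof}

\begin{definition}\label{d-basic}
A {\em basic family} of~$G$ is a family~$\cQ$ of subsets of~$V$, called {\em basic sets}, that contains all singletons and whose other members have the form $N(x)\cap N(y)$ with $x,y\in V$.
A set is {\em $k$-small} if it is contained in a union of at most~$k$ basic sets.
A distribution~$\mu$ on~$V$ is {\em $\delta$-spread} if $\mu(Q)\leq\delta$ for all $Q\in\cQ$.

Let $g:(0,1)\to(0,1)$.
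The family~$\cQ$ is {\em $g$-good} if, for every $\gamma\in(0,1)$ and every $g(\gamma)$-spread distribution~$\nu$, two vertices drawn independently from~$\nu$ are adjacent with probability less than~$\gamma$.
\end{definition}

The {\em VC-dimension} of a family~${\cal R}$ of subsets of a finite set~$\Omega$ is the largest size of a set $B\subseteq\Omega$ such that every subset of~$B$ has the form $B\cap R$ with $R\in{\cal R}$.
We use two classical facts about families of VC-dimension at most~$d$.
First, their members have at most $(p+1)^d$ distinct intersections with any set of at most~$p$ elements~\cite{Sa72}.
Second, for every $\eta>0$ and every distribution~$\pi$ on~$\Omega$, some subset of~$\Omega$ of size bounded in terms of~$d$ and~$\eta$ meets every member~$R$ with $\pi(R)\geq\eta$; this is the $\eps$-net theorem~\cite{HW87}.

\begin{lemma}\label{l-dual}
For every $\delta>0$ there is a positive integer~$s(\delta)$, depending only on $\delta$, $r$ and~$c$, with the following property.
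Let~$\cQ$ be a basic family of~$G$ and let~$\cT$ be a family of non-empty sets of at most~$r$ vertices each.
Then some $s(\delta)$-small set meets every member of~$\cT$, or there is a distribution on~$\cT$ under which each basic set is met with probability at most~$\delta$.
\end{lemma}

\begin{proof}
For $v\in V$ let $\cQ_v=\{Q\in\cQ\;|\;v\in Q\}$.
We first bound the VC-dimension of the family $\{\cQ_v\;|\;v\in V\}$ on the ground set~$\cQ$.
By Lemma~\ref{l-ramsey}, the family of neighbourhoods~$N(v)$ has VC-dimension less than~$\rho$.
Consider~$p$ basic sets.
Unless~$\{v\}$ is one of them, which of them contain~$v$ is determined by the intersection of~$N(v)$ with a fixed set of at most~$2p$ vertices.
So at most $(2p+1)^\rho+p$ patterns occur.
This is less than~$2^p$ when~$p$ is large in terms of~$\rho$, which gives the bound.

We may assume that $\cT\neq\emptyset$ and that the second outcome fails.
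By the minimax theorem there is a distribution~$\pi$ on~$\cQ$ under which each $T\in\cT$ is met with probability greater than~$\delta$.
Then each~$T$ contains a vertex~$v$ with $\pi(\cQ_v)\geq\delta/r$.
By the $\eps$-net theorem, a bounded number of basic sets cover all such vertices.\qed
\end{proof}

The next definition describes what could make our dynamic program fail.

\begin{definition}\label{d-refuge}
Given a basic family of~$G$, a {\em $K$-refuge} is a family of subsets of~$V$, called {\em hard} sets, with the following properties.
\begin{description}
\item[(R1)] The set~$V$ is hard and the empty set is not.
\item[(R2)] Every superset of a hard set is hard.
\item[(R3)] If $X,S\subseteq V$, the set~$X$ is hard and $N(X)\cup S$ is $K$-small, then $X\setminus S$ has a hard component.
\end{description}
\end{definition}

\begin{theorem}\label{t-refuge}
For all $r$, $c$ and~$g$ there is a constant~$K$ such that no $c$-colourable $P_r$-free graph has a $K$-refuge with respect to a $g$-good basic family.
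\end{theorem}

\begin{proof}
We choose constants in the following order.
Let
\[
\eps=\frac{1}{20r^2},\qquad \delta_0=\min\{g(\eps/8),\,\eps/8\},\qquad h=s(\delta_0).
\]
Let~$m$ be a positive integer with $0.9^m<\eps/6$, and let
\[
\delta=\min\Bigl\{\delta_0,\frac{\eps}{2mh}\Bigr\},\qquad s=s(\delta),\qquad b=3mh+s,\qquad K=rb+h.
\]
Suppose that~$G$ has a $K$-refuge with respect to a $g$-good basic family.
We will find an induced~$P_r$.

For a distribution~$\mu$ on~$V$, let $Z(\mu)=\{z\in V\;|\;\mu(N[z])\geq\eps\}$.
If~$\mu$ is $\delta$-spread and $\mu(X)=1$, then we call~$Z(\mu)$ a {\em cluster of~$X$}.
Note that a cluster of~$X$ is also a cluster of every superset of~$X$.

\clm{\label{c-small}Every cluster is $h$-small.}
Suppose that the cluster~$Z(\mu)$ is not $h$-small.
Lemma~\ref{l-dual}, applied to its one-element subsets, gives a $\delta_0$-spread distribution~$\nu$ on~$Z(\mu)$.
The distribution $(\mu+\nu)/2$ is also $\delta_0$-spread.
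Two vertices drawn independently from it are equal or adjacent with probability at least $\frac14\sum_z\nu(z)\mu(N[z])\geq\eps/4$, and equal with probability at most $\delta_0\leq\eps/8$.
So they are adjacent with probability at least~$\eps/8$.
As $\delta_0\leq g(\eps/8)$ and the basic family is $g$-good, this is a contradiction, and Claim~\ref{c-small} follows.

\medskip
Let~$X$ be a connected hard set.
An {\em anchor} of~$X$ is a pair $(R,\alpha)$, where $R\subseteq X$ is hard and~$\alpha$ is a distribution on~$X$, such that
\begin{enumerate}
\item[(a)] $N(R)\cap X$ is $3mh$-small, and
\item[(b)] for every cluster~$Z$ of~$X$, every connected hard subset of $R\setminus Z$ lies in a component~$C$ of $X\setminus Z$ with $\alpha(C)\geq 0.9$.
\end{enumerate}

\clm{\label{c-anchor}Every connected hard set~$X$ has an anchor.}
Among the connected hard sets $R_0\subseteq X$ for which $N(R_0)\cap X$ is covered by at most~$2m$ clusters of~$X$, choose one that is minimal under inclusion.
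This is possible because~$X$ itself qualifies.
Let $Z(\mu_1),\ldots,Z(\mu_p)$ be the covering clusters, where $0\leq p\leq 2m$.
Fix $u\in R_0$, and let~$\lambda$ be the measure on~$X$ obtained from $\mu_1+\cdots+\mu_p$ by adding mass~$m$ at~$u$.
Then $\lambda(X)\leq 3m$.

For $0\leq j\leq m$, a {\em $j$-pair} is a pair $(Y,D)$ in which~$Y$ is a union of at most~$j$ clusters of~$X$ and~$D$ is a hard component of $R_0\setminus Y$.
Let $C(Y,D)$ be the component of $X\setminus Y$ containing~$D$.
We show that every $j$-pair satisfies
\begin{equation}\label{e-mass}
\lambda(C(Y,D))\geq m\eps/2.
\end{equation}
If $D=R_0$, then this holds because $u\in D$.
Otherwise, by the minimality of~$R_0$, the set $N(D)\cap X$ is not covered by~$2m$ clusters of~$X$.
It is contained in $Y\cup Z(\mu_1)\cup\cdots\cup Z(\mu_p)$, and~$Y$ is a union of at most~$m$ clusters.
Hence for more than~$m$ indices~$i$ there is a vertex $z\in Z(\mu_i)$ that lies in $(N(D)\cap X)\setminus Y$.
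Such a vertex belongs to $C(Y,D)$, and so $N[z]\cap X\subseteq C(Y,D)\cup Y$.
By Claim~\ref{c-small} we have $\mu_i(Y)\leq mh\delta\leq\eps/2$.
Thus $\mu_i(C(Y,D))\geq\eps/2$, and summing over these indices gives~(\ref{e-mass}).

Let~$a_j$ be the minimum of $\lambda(C(Y,D))$ over all $j$-pairs; note that $(\emptyset,R_0)$ is a $j$-pair.
We have $a_0\leq 3m$ and $a_m\geq m\eps/2$.
As $0.9^m<\eps/6$, there is an index $j<m$ with $a_{j+1}\geq 0.9a_j$.
Let $(Y,R)$ be a $j$-pair that attains~$a_j$, and let~$\alpha$ be the restriction of~$\lambda$ to $C(Y,R)$, divided by~$a_j$.

The set $N(R)\cap X$ is contained in $Y\cup(N(R_0)\cap X)$, so it is covered by~$3m$ clusters.
This gives~(a).
For~(b), let~$Z$ be a cluster of~$X$ and let $D\subseteq R\setminus Z$ be connected and hard.
The component~$D'$ of $R_0\setminus(Y\cup Z)$ containing~$D$ is hard by~(R2), so $(Y\cup Z,D')$ is a $(j+1)$-pair.
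The set $C'=C(Y\cup Z,D')$ is a connected subset of $X\setminus Y$ that meets~$R$, so $C'\subseteq C(Y,R)$.
Hence $\alpha(C')\geq a_{j+1}/a_j\geq 0.9$.
As~$C'$ lies in the component of $X\setminus Z$ containing~$D$, this gives~(b) and proves Claim~\ref{c-anchor}.

\medskip
Let~$\alpha$ be a distribution on a set~$X$.
An induced path $v_1\cdots v_\ell$ of~$G[X]$ is {\em $(X,\alpha)$-tied} if there is a connected set $A\subseteq X$, called a {\em witness}, such that
\[
v_1\in A,\qquad \alpha(A)\geq 0.6,\qquad A\cap N[\{v_2,\ldots,v_\ell\}]\subseteq\{v_1\}.
\]

\clm{\label{c-path}Let $1\leq\ell\leq r$, let~$X$ be a connected hard set such that~$N(X)$ is $(r-\ell)b$-small, and let $(R,\alpha)$ be an anchor of~$X$.
Then, for every $s$-small set~$S$, some $(X,\alpha)$-tied path on~$\ell$ vertices is disjoint from~$S$.}
We use induction on~$\ell$.
By~(a), the set $N(R)\cup S$ is $(r-\ell+1)b$-small.
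By~(R3), the set $R\setminus S$ has a hard component~$X'$.
Since $N(X')\subseteq N(R)\cup S$, the set~$N(X')$ is $(r-\ell+1)b$-small.
If $\ell=1$, then any vertex of~$X'$ is a suitable path, with witness~$X$.

Now let $\ell\geq 2$, and let $(R',\alpha')$ be an anchor of~$X'$.
Let~$\cT$ be the family of vertex sets of $(X',\alpha')$-tied paths on $\ell-1$ vertices.
For each $T\in\cT$ fix an ordering as a tied path and a witness $A_T\subseteq X'$.
By the induction hypothesis, no $s$-small set meets every member of~$\cT$.
So by Lemma~\ref{l-dual} we can draw~$T$ at random from~$\cT$ in such a way that each basic set is met with probability at most~$\delta$.
Let~$\mu$ be the distribution of a uniformly chosen vertex of this random path.
Then~$\mu$ is $\delta$-spread, so $Z=Z(\mu)$ is a cluster of~$X'$ and of~$X$.
For every vertex $v\notin Z$ we have
\begin{equation}\label{e-miss}
\Pr[v\in N[T]]\leq(\ell-1)\,\mu(N[v])<r\eps.
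\end{equation}

By~(a) and Claim~\ref{c-small}, the set $N(R')\cup Z$ is $K$-small, since $(r-\ell+1)b+3mh+h\leq K$.
So $R'\setminus Z$ has a hard component~$D$.
Let~$C'$ and~$C$ be the components of $X'\setminus Z$ and of $X\setminus Z$, respectively, that contain~$D$.
Then $C'\subseteq C$.
As $D\subseteq R'\subseteq R$, we may apply~(b) to both anchors, and we obtain $\alpha'(C')\geq 0.9$ and $\alpha(C)\geq 0.9$.

Every $T\in\cT$ satisfies $\alpha'(A_T\cap C')\geq 1/2$.
By averaging, there is a vertex $a'\in C'$ with $\Pr[a'\in A_T]\geq 1/2$.
For each $a\in C$ fix a path~$W_a$ in~$C$ from~$a'$ to~$a$ with fewer than~$r$ vertices.
These paths avoid~$Z$ and do not depend on~$T$, so~(\ref{e-miss}) gives
\[
\Pr\bigl[\,W_a\cap N[T]\neq\emptyset\;\bigm|\;a'\in A_T\,\bigr]\leq 2r^2\eps=0.1.
\]
Let $C_T=\{a\in C\;|\;W_a\cap N[T]=\emptyset\}$.
Conditioned on $a'\in A_T$, the expected value of~$\alpha(C_T)$ is at least $0.9\cdot0.9$.
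Hence we can fix a path $T=v_2\cdots v_\ell$ in~$\cT$ with $a'\in A_T$ and $\alpha(C_T)\geq 0.6$.
In particular $C_T\neq\emptyset$, so $a'\notin N[T]$.

Let~$W$ be a shortest path in~$A_T$ from~$a'$ to~$v_2$, let~$v_1$ be the vertex before~$v_2$ on~$W$, and let
\[
A=(W\setminus\{v_2\})\cup\bigcup_{a\in C_T}W_a.
\]
This is a union of paths in~$X$ that all contain~$a'$, so it is connected.
It contains~$C_T$, so $\alpha(A)\geq 0.6$.
The paths~$W_a$ with $a\in C_T$ avoid~$N[T]$.
The set $W\setminus\{v_2\}$ avoids $N[\{v_3,\ldots,v_\ell\}]$ because~$A_T$ is a witness, and its only vertex adjacent to~$v_2$ is~$v_1$ because~$W$ is a shortest path.
Thus $v_1v_2\cdots v_\ell$ is an induced path and is $(X,\alpha)$-tied with witness~$A$.
It lies in~$X'$, so it is disjoint from~$S$.
This proves Claim~\ref{c-path}.

\medskip
By~(R1) and~(R3), some component~$X$ of~$V$ is hard, and $N(X)=\emptyset$.
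Claims~\ref{c-anchor} and~\ref{c-path}, with $\ell=r$ and $S=\emptyset$, now give an induced~$P_r$ in~$G$, a contradiction.\qed
\end{proof}

\section{Independent Feedback Vertex Sets of $P_r$-free Graphs}\label{s-ind}

We describe our algorithm for a general labelling problem, so that we can reuse it later.
A {\em labelling instance} consists of a graph $G=(V,E)$, an explicit finite list of labels for each vertex, a rational cost for each vertex and each label in its list, and a set of allowed pairs of labels for each edge.
A {\em labelling} of a set $X\subseteq V$ gives each vertex of~$X$ a label from its list; its cost is the sum of the costs of these choices.
A {\em solution} is a labelling of~$V$ that puts an allowed pair on every edge.
We regard labellings as sets of vertex--label pairs, and write~$\phi|_X$ for the restriction of~$\phi$ to~$X$.

The algorithm also receives a list of labellings of subsets of~$V$, which we call {\em hints}.
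The basic family in the next lemma may depend on the solution and is not part of the input.

\begin{lemma}\label{l-algo}
Fix $r$, $c$ and~$g$.
Consider a labelling instance on a $P_r$-free graph~$G$, together with a list of hints.
Suppose that, for every solution~$\phi$, the graph~$G$ is $c$-colourable and has a $g$-good basic family~$\cQ$ such that~$\phi|_Q$ is a hint for all $Q\in\cQ$.
Then in polynomial time we can find a solution of minimum cost or determine that there is no solution.
\end{lemma}

\begin{proof}
Fix linear orders on~$V$ and on each list.
We order the labellings of any given set by cost, breaking ties lexicographically.
Let~$K$ be the constant of Theorem~\ref{t-refuge}.
Let~$\Sigma$ consist of all labellings that are unions of at most~$K$ hints, including the empty labelling, and let~$V_\sigma$ be the domain of $\sigma\in\Sigma$.

We keep a table with one {\em cell} $(\sigma,C)$ for each $\sigma\in\Sigma$ and each component~$C$ of $V\setminus V_\sigma$.
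A labelling of~$C$ {\em fits}~$\sigma$ if, together with~$\sigma$, it puts an allowed pair on every edge with an end-vertex in~$C$.
At any time the cell $(\sigma,C)$ is empty or holds one labelling of~$C$ that fits~$\sigma$.
Initially all cells are empty.
Let~$M$ be the number of cells.
We perform $M+1$ rounds, each consisting of the following two steps.
\begin{enumerate}
\item For each $\tau\in\Sigma$, let~$\psi_\tau$ be the union of~$\tau$ and the contents of all cells $(\tau,C)$.
\item For each cell $(\sigma,C)$, consider its current content and all restrictions~$\psi_\tau|_C$ that label the whole of~$C$ and fit~$\sigma$.
Store the first of these in our order, if there are any.
\end{enumerate}
Among all labellings~$\psi_\tau$ computed in any round, we return the first, in our order, that is a solution.
If there is none, we return \texttt{no}.
As~$K$ is a constant, this takes polynomial time.

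The algorithm is clearly correct if there is no solution.
Otherwise let~$\phi$ be the first solution in our order, and let~$\cQ$ be the corresponding basic family.
If $\sigma\subseteq\phi$ and $(\sigma,C)$ is a cell, then~$\phi|_C$ is the first labelling of~$C$ that fits~$\sigma$.
Indeed, $N(C)\subseteq V_\sigma$, so substituting an earlier one into~$\phi$ would give an earlier solution.
Call a cell $(\sigma,C)$ {\em finished} if $\sigma\subseteq\phi$ and the cell holds~$\phi|_C$.
A finished cell stays finished, so there is a round in which no new cell becomes finished.

Consider the labellings~$\psi_\tau$ of that round, and call $X\subseteq V$ {\em hard} if none of them contains~$\phi|_X$.
The empty set is not hard, and~(R2) holds.
To verify~(R3), let~$X$ be hard and let $N(X)\cup S$ be $K$-small.
By our assumption on the hints, there is a $\sigma\in\Sigma$ with $\sigma\subseteq\phi$ and $N(X)\cup S\subseteq V_\sigma$.
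As~$\psi_\sigma$ does not contain~$\phi|_X$, some cell $(\sigma,C)$ with $C\cap X\neq\emptyset$ is unfinished at the start of the round.
It is still unfinished after Step~2, so no~$\psi_\tau$ contains~$\phi|_C$, that is,~$C$ is hard.
The set~$C$ is connected, meets~$X$ and avoids $N(X)\cup S$.
It therefore lies in a component of $X\setminus S$, and this component is hard by~(R2).

If~$V$ were hard, then the hard sets would form a $K$-refuge, contrary to Theorem~\ref{t-refuge}.
Hence $\psi_\tau=\phi$ for some~$\tau$, and the algorithm returns~$\phi$.\qed
\end{proof}

It remains to find a good basic family for our problem.

\begin{lemma}\label{l-ifvs}
Let $G=(V,E)$ be a graph and let $F\subseteq V$ be such that $V\setminus F$ is independent.
The singletons and the sets $N(x)\cap N(y)$ for distinct $x,y\in F$ form a $g$-good basic family for $g(\gamma)=\gamma^2/9$.
\end{lemma}

\begin{proof}
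Let~$\nu$ be $g(\gamma)$-spread and draw $x$, $y$ and~$z$ independently from~$\nu$.
Suppose that~$x$ and~$z$ are adjacent with probability at least~$\gamma$.
Every edge has an end-vertex in~$F$, so the expected value of $\nu(N(z)\cap F)$ is at least~$\gamma/2$.
By convexity, $x$ and~$y$ both lie in $N(z)\cap F$ with probability at least~$\gamma^2/4$.
In that event, either $x=y$, or $N(x)\cap N(y)$ is a basic set containing~$z$.
Each of these has probability at most~$g(\gamma)$, and $2g(\gamma)<\gamma^2/4$, a contradiction.\qed
\end{proof}

We can now prove our main result.

\begin{theorem}\label{t-main}
For every fixed~$r$ there is a polynomial-time algorithm that, given a $P_r$-free graph with rational vertex weights, finds an independent feedback vertex set of minimum weight or determines that none exists.
\end{theorem}

\begin{proof}
Let $G=(V,E)$ have~$n$ vertices.
The labels of a vertex~$v$ are a symbol~$*$, whose cost is the weight of~$v$, and all pairs $(d,p)\in\{0,\ldots,n-1\}\times V$, whose cost is~$0$.
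We call~$d$ the {\em depth} and~$p$ the {\em parent} of~$v$.
A pair of labels is allowed on an edge if exactly one of them is~$*$, or if neither is~$*$ and one end-vertex has the other as its parent and has depth greater by one.

Let~$\phi$ be a solution and let~$F$ be the set of vertices not labelled~$*$.
Then $V\setminus F$ is independent.
Moreover,~$G[F]$ is a forest, since a vertex of maximum depth on a cycle of~$G[F]$ would have both of its neighbours on the cycle as its parent.
Conversely, every independent feedback vertex set~$S$ is the set of vertices labelled~$*$ in some solution: root each tree of $G-S$, use the true depths and parents, and make each root its own parent.
So it suffices to find a solution of minimum cost.

As hints we take all labellings of single vertices, and all labellings of sets $N(x)\cap N(y)$ in which at most one vertex has a label other than~$*$.
There are~$O(n^5)$ of these.
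For~$\phi$ and~$F$ as above,~$G$ is $3$-colourable, and we use the basic family of Lemma~\ref{l-ifvs}.
Two distinct vertices of~$F$ have at most one common neighbour in~$F$, as~$G[F]$ has no $4$-cycle.
Hence the restriction of~$\phi$ to each basic set is a hint, and Lemma~\ref{l-algo} applies.\qed
\end{proof}

In particular, {\sc Near-Bipartiteness} is polynomial-time solvable for $P_r$-free graphs.
Every linear forest~$H$ is an induced subgraph of some path, and every other graph contains an induced cycle or claw.
So Theorem~\ref{t-main} and the hardness result of~\cite{BDFJP19} quoted in Section~\ref{s-intro} give the full classification.

\begin{corollary}\label{c-dichotomy}
For $H$-free graphs, {\sc Independent Feedback Vertex Set} is polynomial-time solvable if~$H$ is a linear forest, and \NP-complete otherwise.
\end{corollary}

A change of labels settles the case of paths in the conjecture of Hertz et~al.~\cite{HLRZW18}.

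\begin{corollary}\label{c-dim}
For every fixed~$r$, {\sc Dominating Induced Matching} is polynomial-time solvable for $P_r$-free graphs.
\end{corollary}

\begin{proof}
The labels of~$v$ are~$*$ and the neighbours of~$v$, all of cost~$0$.
On an edge~$uv$ we allow~$u$ to have label~$v$ and~$v$ to have label~$u$.
We also allow one end-vertex to have label~$*$ and the other to have a label outside $\{*,u,v\}$.
Solutions correspond to partitions of~$V$ into an independent set, labelled~$*$, and a set~$F$ inducing a $1$-regular graph.
As~$G[F]$ is a forest, we can define the hints and finish as in the proof of Theorem~\ref{t-main}.\qed
\end{proof}

\section{Independent Odd Cycle Transversal}\label{s-odd}

For $3$-colourings we take as basic sets those common neighbourhoods that happen to be monochromatic.
Proving that this family is good requires $P_r$-freeness.
We start with an observation that we will also use in Section~\ref{s-clique}.

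\begin{lemma}\label{l-sample}
Let~$\nu$ be $\delta$-spread with respect to a basic family, and suppose that two vertices drawn independently from~$\nu$ are adjacent with probability at least~$\gamma$.
Draw $z,x_1,\ldots,x_\rho$ independently from~$\nu$.
Then, with probability at least $\gamma^\rho-\rho^2\delta$, the vertices $x_1,\ldots,x_\rho$ are distinct neighbours of~$z$ and no set $N(x_i)\cap N(x_j)$ with $i<j$ is basic.
\end{lemma}

\begin{proof}
The probability that every~$x_i$ is adjacent to~$z$ is the expected value of $\nu(N(z))^\rho$, which is at least~$\gamma^\rho$ by convexity.
For each pair $i<j$, the probability that $x_i=x_j$ is at most~$\delta$.
So is the probability that $N(x_i)\cap N(x_j)$ is a basic set containing~$z$, because~$z$ is independent of~$x_i$ and~$x_j$.\qed
\end{proof}

\begin{lemma}\label{l-colour}
Let~$\phi$ be a $3$-colouring of a $P_r$-free graph~$G$ and let $\rho=\rho(r,3)$.
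The singletons and those sets $N(x)\cap N(y)$ on which~$\phi$ is constant form a $g$-good basic family for $g(\gamma)=\gamma^\rho/(3\rho^3)$.
\end{lemma}

\begin{proof}
Let $\delta=g(\gamma)$, and suppose that some $\delta$-spread distribution~$\nu$ yields adjacent vertices with probability at least~$\gamma$.
For each triple $(x,y,z)$ of vertices, fix a vertex $w(x,y,z)\in N(x)\cap N(y)$ whose colour differs from that of~$z$, if there is one.
Whenever $w=w(x,y,z)$ is defined, every vertex of $N(w)\cap N(z)$ has the third colour, so this set is basic.

Draw $z,x_1,\ldots,x_\rho$ independently from~$\nu$, and write $w_{ij}=w(x_i,x_j,z)$ for $i<j$.
If $k\notin\{i,j\}$, then~$x_k$ is independent of $(x_i,x_j,z)$.
So the probability that~$w_{ij}$ is defined and $x_k\in N(w_{ij})\cap N(z)$ is at most~$\delta$.
As $\gamma^\rho-\rho^2\delta-\rho^3\delta>0$, there is an outcome in which none of these events occurs and the conclusion of Lemma~\ref{l-sample} holds.

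In this outcome no set $N(x_i)\cap N(x_j)$ is monochromatic, so every~$w_{ij}$ is defined.
Every~$x_k$ is adjacent to~$z$, so the only neighbours of~$w_{ij}$ among $x_1,\ldots,x_\rho$ are~$x_i$ and~$x_j$.
This contradicts Lemma~\ref{l-ramsey}.\qed
\end{proof}

\begin{theorem}\label{t-colour}
For every fixed~$r$ there is a polynomial-time algorithm that, given a $P_r$-free graph with lists $L(v)\subseteq\{1,2,3\}$ and a rational cost for each vertex and colour, finds a proper colouring from the lists of minimum cost or determines that none exists.
\end{theorem}

\begin{proof}
The labels of~$v$ are the colours in~$L(v)$, and a pair is allowed on an edge if its two colours differ.
The hints are the constant labellings of singletons and of sets $N(x)\cap N(y)$.
By Lemma~\ref{l-colour}, we may apply Lemma~\ref{l-algo} with $c=3$.\qed
\end{proof}

A minimum independent odd cycle transversal is obtained by giving cost~$1$ to colour~$1$ and cost~$0$ to the other two colours.
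{\sc $3$-Colouring} is \NP-complete for graphs of girth at least any given constant~\cite{EHK98} and for line graphs~\cite{Ho81}, which are claw-free.
As noted in~\cite{BDFJP19}, this hardness carries over to {\sc Independent Odd Cycle Transversal}.

\begin{corollary}\label{c-odd}
For $H$-free graphs, each of the problems {\sc Independent Odd Cycle Transversal}, {\sc $3$-Colouring} and {\sc List $3$-Colouring} is polynomial-time solvable if~$H$ is a linear forest, and \NP-complete otherwise.
\end{corollary}

\section{Graphs of Bounded Clique Number}\label{s-clique}

Lemma~\ref{l-ifvs} relies on the deleted vertices being independent.
With a larger basic family we can replace this assumption by a bound on the chromatic number.

\begin{lemma}\label{l-forest}
For all~$r$ and~$c$ there is a function~$g$ with the following property.
Let~$G$ be a $c$-colourable $P_r$-free graph and let~$G[F]$ be a forest.
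Then the singletons and those sets $N(x)\cap N(y)$ that contain at most one vertex of~$F$ form a $g$-good basic family.
\end{lemma}

\begin{proof}
Let $\rho=\rho(r,c)$.
Given~$\gamma$, let $\eta=\gamma^\rho/(2\rho^3)$ and $q=\lceil 2/\eta\rceil$, and choose $\delta=g(\gamma)>0$ with $(\rho^2+\rho q^2)\delta<\gamma^\rho/2$.
Suppose that some $\delta$-spread distribution~$\nu$ yields adjacent vertices with probability at least~$\gamma$.

Call $f\in F$ {\em heavy} if $\nu(N(f))\geq\eta$, and {\em light} otherwise.
The common neighbourhood of two distinct vertices of~$F$ is basic.
Hence the union of the neighbourhoods of~$q$ heavy vertices would have measure at least $q\eta-q^2\delta>1$.
So there are fewer than~$q$ heavy vertices, and the set~$B$ of vertices with at least two heavy neighbours satisfies $\nu(B)\leq q^2\delta$.
For each pair $(x,y)$ of vertices, fix a light vertex $w(x,y)\in F\cap N(x)\cap N(y)$, if there is one.
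There is one whenever $x\notin B$ and $N(x)\cap N(y)$ is not basic.

Draw $z,x_1,\ldots,x_\rho$ independently from~$\nu$.
The probability that some~$x_i$ lies in~$B$ is at most $\rho q^2\delta$.
The probability that, for some $i<j$ and $k\notin\{i,j\}$, the vertex $w(x_i,x_j)$ is defined and adjacent to~$x_k$ is at most $\rho^3\eta=\gamma^\rho/2$.
By the choice of~$\delta$, there is an outcome in which neither event occurs and the conclusion of Lemma~\ref{l-sample} holds.
Then the vertices~$x_i$ and $w(x_i,x_j)$ contradict Lemma~\ref{l-ramsey}.\qed
\end{proof}

\begin{theorem}\label{t-clique}
For all fixed~$r$ and~$\omega$, a feedback vertex set of minimum weight and a vertex cover of minimum weight can be found in polynomial time in $P_r$-free graphs of clique number at most~$\omega$.
\end{theorem}

\begin{proof}
Gy\'arf\'as~\cite{Gy87} proved that these graphs are $c$-colourable for a constant~$c$ depending only on~$r$ and~$\omega$.
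For feedback vertex sets, take the labelling instance from the proof of Theorem~\ref{t-main} and also allow $(*,*)$ on every edge.
For vertex covers, use the label~$*$ with the same cost and one further label of cost~$0$, and require a~$*$ on every edge.
In both cases the vertices not labelled~$*$ in a solution induce a forest.
Define the hints as in the proof of Theorem~\ref{t-main}, and apply Lemmas~\ref{l-algo} and~\ref{l-forest}.\qed
\end{proof}

\section{Conclusions}\label{s-con}

We have determined the complexity of {\sc Independent Feedback Vertex Set}, {\sc Independent Odd Cycle Transversal} and {\sc $3$-Colouring} for $H$-free graphs for every~$H$.
Table~\ref{t-table} compares our results with earlier ones.
Two natural extensions are impossible unless ${\sf P}=\NP$, since {\sc $4$-Colouring} is \NP-complete for $P_7$-free graphs~\cite{Hu16} and {\sc Odd Cycle Transversal} is \NP-complete for $P_6$-free graphs~\cite{DFJPPR20}.

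\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
& previously & this paper\\
\hline
{\sc Independent Feedback Vertex Set} & $r\leq 5$~\cite{BDFJP19} & all $r$\\
{\sc Near-Bipartiteness} & $r\leq 5$~\cite{BDFJP19} & all $r$\\
{\sc Independent Odd Cycle Transversal} & $r\leq 5$~\cite{BDFJP19} & all $r$\\
{\sc (List) $3$-Colouring} & $r\leq 7$~\cite{BCMSSZ18} & all $r$\\
{\sc Dominating Induced Matching} & $r\leq 10$~\cite{BM24} & all $r$\\
{\sc Feedback Vertex Set}, bounded clique number & $r\leq 7$~\cite{CCKPR25} & all $r$\\
{\sc Vertex Cover}, bounded clique number & $r\leq 7$~\cite{CCKPR25} & all $r$\\
\hline
\end{tabular}
\vspace*{2mm}
\caption{Fixed values of~$r$ for which each problem is polynomial-time solvable for $P_r$-free graphs.
The middle column gives the best earlier results known to us.}\label{t-table}
\end{table}

We have not been able to remove the bound on the clique number from Theorem~\ref{t-clique}, so {\sc Vertex Cover} and {\sc Feedback Vertex Set} remain open for general $P_r$-free graphs with $r\geq 7$.
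Our proof breaks down at Lemma~\ref{l-ramsey}, which fails already for split graphs.

Finally, our exponents are very large, and for $r=5$ we do not improve on the $O(n^{16})$ bound of~\cite{BDFJP19}.
By Theorem~\ref{t-w1} some growth with~$r$ is to be expected.
Can {\sc Independent Feedback Vertex Set} be solved for $P_r$-free graphs with an exponent that is polynomial in~$r$?

\end{document}
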